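\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Spa}{\on{Spa}}
\newcommand{\Spd}{\on{Spd}}
\newcommand{\Map}{\on{Map}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\cInd}{\on{c-Ind}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Et}{\mathrm{\acute{E}t}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\B}{\mathfrak B}
\newcommand{\F}{\mathbb F}
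\newcommand{\W}{\mathbb W}
\newcommand{\A}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}

\begin{document}
\title{The \'etale topos of $\Bun_G$ is the reversed topos of the Kottwitz stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that \'etale sheaves of spaces on $\Bun_G$ are the same as sheaves on the Kottwitz stack $\B(G)$ with all specializations reversed. The equivalence is pullback along a morphism of v-stacks whose fibers are contractible with respect to the unit ball. It identifies the scheme-theoretic and analytic local Langlands categories, with their tensor products, for every ring of coefficients, including $\F_p$. As an application we extend to $\ell=p$ the description of sheaves on $\Bun_G$ given by Fargues and Scholze. The category is glued from smooth representations, the charts $\M_b$ compute the gluing, and over a $p$-adic field it is compactly generated.
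\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a non-Archimedean local field $E$ with uniformizer $\pi$ and residue field $\F_q$ of characteristic $p$. Fix also an algebraic closure $k$ of $\F_q$ and a connected reductive $E$-group $G$, which need not be quasi-split.

\subsection{Motivation and context}
The Kottwitz set $B(G)$ is the set of points of two stacks. The Kottwitz stack $\B(G)$ classifies $G$-isocrystals on perfect schemes and carries Zhu's category $\Shv^!(\B(G),\Lambda)$ \cite{Zhu25}. The stack $\Bun_G$ classifies $G$-bundles on the Fargues--Fontaine curve and carries the category $\D_\et(\Bun_G,\Lambda)$ of Fargues--Scholze \cite{FS24}. Each category is a candidate for the automorphic side of the categorical local Langlands correspondence, and each is glued from smooth representations of the groups $G_b(E)$. The closure relations in the two stacks, however, are opposite.

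Gleason, Ivanov and Zillinger \cite{GIZ} proposed that the two categories agree because the two stacks are forms of a single geometric object. They linked the stacks by a correspondence, the stack of meromorphic $G$-bundles. Building on this, Gleason, Hamann, Ivanov, Louren\c co and Zou \cite{GHILZ} constructed an equivalence of the two categories for quasi-split $G$ and for $\Lambda$ killed by a power of a prime $\ell\ne p$. Their functor is assembled from compactly supported direct images, so it belongs to the $\ell$-adic six-functor formalism.

One would like a statement about the stacks themselves, prior to any choice of coefficients. The case $\ell=p$ is a test for such a statement. There smooth base change is unavailable, and the structure theory of $\D_\et(\Bun_G,\Lambda)$ in \cite{FS24} does not apply. We prove such a statement and draw its consequences at $p$.

\subsection{Main results}
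Following \cite{GIZ}, a \emph{comb} is an affine scheme whose connected components are spectra of valuation rings with algebraically closed fraction field. Combs form a basis of the v-topology, and an \'etale sheaf on a comb $X$ is just a sheaf on $|X|$. Let $|X|^\op$ be the Hochster dual of $|X|$. Its quasi-compact opens are the constructible closed subsets of $X$. For a stack $\X$ on perfect schemes we put
\[
\Et^\rev(\X)=\varprojlim_{X\to\X}\on{Sh}(|X|^\op),\qquad
\D^\rev(\X,\Lambda)=\varprojlim_{X\to\X}\D(|X|^\op,\Lambda),
\]
where $X$ runs over combs and $\on{Sh}$ denotes truncated sheaves of spaces. This is the \emph{reversed topos} of $\X$. No analytic geometry enters its definition.

Let $\X^\natural$ be the v-sheafification of $(R,R^+)\mapsto\X(R^\circ/R^{\circ\circ})$. It comes with a pullback functor $s^*\colon\Et^\rev(\X)\to\Et(\X^\natural)$, where $\Et$ denotes truncated \'etale sheaves of spaces.

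\begin{theorem}[Theorem \ref{main}]\label{introA}
There is a natural morphism of v-stacks $\spe\colon\Bun_G\to\B(G)^\natural$, and both functors
\[
\Et^\rev(\B(G))\xrightarrow{\ s^*\ }\Et(\B(G)^\natural)\xrightarrow{\ \spe^*\ }\Et(\Bun_G)
\]
are equivalences. For every commutative ring $\Lambda$ they induce a t-exact symmetric monoidal equivalence
\[
\Psi\colon\D^\rev(\B(G),\Lambda)\xrightarrow{\ \simeq\ }\D_\et(\Bun_G,\Lambda),
\]
which commutes with pullback along homomorphisms of reductive groups.
\end{theorem}

For $\Lambda=\F_\ell$ with $\ell\ne p$, the source of $\Psi$ is Zhu's category (Proposition \ref{zhu}). Away from $p$ there is also a relative statement. Let $\mathbb B$ be the closed unit ball.

\begin{theorem}[Proposition \ref{ball}]\label{introB}
Let $Y\to\B(G)^\natural$ be a map of v-stacks. Let $F$ be a v-hypersheaf of spaces on $Y$ such that $F(S)\simeq F(S\times\mathbb B)$ for all affinoid perfectoid $S\to Y$. Then
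\[F(Y)\simeq F(Y\times_{\B(G)^\natural}\Bun_G).\]
\end{theorem}

Thus pullback along every base change of $\spe$ is fully faithful in any ball-invariant sheaf theory with v-hyperdescent. This does not cover $\F_p$-sheaves, and the proof of Theorem \ref{introA} does not use it.

We turn to the application. Let $j_b\colon\Bun_G^b\to\Bun_G$ be a Newton stratum and $\M_b=[\tM_b/\underline{G_b(E)}]$ its Fargues--Scholze chart. Write $\tM_b^\circ$ for the complement of the origin in $\tM_b$.

\begin{theorem}[\S\ref{modp}]\label{introC}
Let $\Lambda$ be a commutative ring.
\begin{enumerate}
\item $\D_\et(\Bun_G^b,\Lambda)$ is the left completion of the derived category of smooth $\Lambda$-representations of $G_b(E)$.
\item For $K\subseteq G_b(E)$ compact open and $F\in\D_\et(\Bun_G,\Lambda)$ there is a natural exact triangle
\[
\RHom(j_{b!}\cInd_K^{G_b(E)}\Lambda,F)\to R\Gamma(K,j_b^*F)\to R\Gamma([\tM_b^\circ/\underline K],F).
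\]
\item Suppose that $E$ has characteristic $0$ and that $\Lambda$ is killed by a power of $p$. Then the objects $j_{b!}\cInd_K^{G_b(E)}\Lambda$, with $K$ torsion-free and pro-$p$, are compact generators of $\D_\et(\Bun_G,\Lambda)$.
\end{enumerate}
\end{theorem}

For torsion coefficients prime to $p$ the corresponding facts are in \cite[Chapter V]{FS24}. There they rest on cohomological smoothness of Banach--Colmez spaces and of the charts.

\subsection{Two known results revisited}
The $(-1)$-truncated part of Theorem \ref{introA} says that the open substacks of $\Bun_G$ correspond to the closed subsets of $|\B(G)|$. This is the topological comparison theorem \cite[Theorem 7.18]{GIZ}. The case $\Lambda=\F_\ell$ gives another proof that the two categories of \cite{GHILZ} are equivalent, by a functor that takes $\otimes^!$ to $\otimes$.

\begin{remark}
We do not compare $\Psi$ with the functor of \cite{GHILZ}, and we make no claim about Hecke operators. All coefficient rings are discrete.
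\end{remark}

\subsection{The method and its sources}
There are two ingredients. The first is a presentation of $\Bun_G$ as a loop group modulo Frobenius conjugation. It places $\Bun_G$ between the stack $\B(G)^\dagger$ of meromorphic bundles and $\B(G)^\natural$. We derive it from the meromorphic comparison theorem of \cite{GIZ} and from a relative form of the description of vector bundles by $\varphi$-modules over $\overline B$ in \cite[Chapitre 11]{FF18}. The construction $\X^\natural$ is a variant of one due to Heuer \cite{Heu21}, which Gleason uses as the target of specialization maps \cite{Gle24}.

The second ingredient is Lemma \ref{contraction}. Absolute Frobenius acts trivially on sections of every sheaf, and it contracts a tube onto its center. Together these facts force the tube and its center to have the same sections. For $\ell\ne p$, statements of this kind are proved in \cite[Proposition V.4.2]{FS24} and \cite{Gle26}. The use of Frobenius as a contraction is familiar from work of Fujiwara and Varshavsky \cite{Fuj97,Var07}.

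\section{Notation and generalities}
Schemes are perfect $k$-schemes, and v-stacks are small v-stacks over $k$. Sizes are controlled by a cutoff cardinal as in \cite[\S4]{Sch17}, which we suppress. We write $\W(A)$ for the $O_E$-Witt vectors, $LG(A)=G(\W(A)[\frac1\pi])$ and $\B=\B(G)$. For an affinoid perfectoid $S=\Spa(R,R^+)$ we put $\overline R=R^\circ/R^{\circ\circ}$. The letter $C$ denotes a complete algebraically closed non-Archimedean field over $k$, and $\Spa C=\Spa(C,O_C)$. Unless qualified, a \emph{sheaf} is a sheaf of spaces which is $n$-truncated for some $n$.

\subsection{\'Etale sheaves}
\begin{definition}
A v-sheaf $F$ on a v-stack $Y$ is \emph{\'etale} if $Y$ has a v-cover by strictly totally disconnected spaces $S$ on which $F$ is pulled back from $|S|$. It is \emph{overconvergent} if one can replace $|S|$ by $\pi_0(S)$. We write $\Et(Y)$ for the category of \'etale sheaves.
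\end{definition}

The same condition on complexes defines the left-complete category $\D_\et(Y,\Lambda)$ of \cite[\S14]{Sch17}.

\begin{lemma}\label{basic}
Let $Y$ be a spatial diamond.
\begin{enumerate}
\item Pullback embeds the sheaves on $Y_\et$ fully faithfully in $\Et(Y)$. On any v-stack, equivalences of \'etale sheaves are detected by sections over geometric points.
\item $\Gamma(Y,-)$ commutes with filtered colimits of $n$-truncated sheaves.
\item If $Y=\varprojlim Y_i$ is a cofiltered limit of spatial diamonds over $Y_0$ and $F\in\Et(Y_0)$, then $\Gamma(Y,F)=\varinjlim\Gamma(Y_i,F)$.
\item If a quasi-compact injection $Y'\subseteq Y$ contains all rank one points and $F$ is overconvergent, then $\Gamma(Y,F)=\Gamma(Y',F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For sheaves on the \'etale site, \cite[Propositions 14.7--14.9]{Sch17} give (1) and (3) for $H^0$ of sheaves of sets, $H^1$ of sheaves of groups and all cohomology of abelian sheaves. Truncated sheaves follow by induction on the Postnikov tower. Part (2) holds since $Y$ is qcqs. For general $F$ in (3), apply the case already treated to the \v Cech nerve of a cover of $Y_0$. This is allowed because a totalization of $n$-truncated spaces is a finite limit. In (4) we may assume by descent that $Y$ is strictly totally disconnected and that $F$ comes from $\pi_0(Y)$. Then $Y'$ is strictly totally disconnected with the same $\pi_0$, and both sides are sections over $\pi_0(Y)$.
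\end{proof}

\subsection{Reversed sheaves and tubes}
In the definition of $\Et^\rev(\X)$ we take the limit of the categories of $n$-truncated sheaves, and then the union over $n$. As in \cite{GIZ}, $\X^\dagger$ and $\X^\Diamond$ are the v-sheafifications of $S\mapsto\X(R^\circ)$ and $S\mapsto\X(R)$. Reduction gives a map $\X^\dagger\to\X^\natural$. We abbreviate $(\Spec A)^\dagger$ to $A^\dagger$.

Products of points form a basis of the v-topology \cite[Remark 2.15]{GIZ}. For such a space $R^\circ=\prod_iO_{C_i}$, so $\Spec R^\circ$ and its closed subscheme $\Spec\overline R$ are combs. The Yoneda lemma then gives
\begin{equation}\label{colim}
\X^\dagger=\varinjlim_{X\to\X}X^\dagger,\qquad\X^\natural=\varinjlim_{X\to\X}X^\natural
\end{equation}
in v-hypersheaves, with $X$ running over combs.

Let $X$ be affine. A geometric point of $X^\natural$ gives a point of $X$ with values in $O_C/C^{\circ\circ}$. This defines a map $s\colon|X^\natural|\to|X|^\op$. It is continuous, since the preimage of $V(f_1,\dots,f_m)$ is the locus where lifts of the $f_i$ are topologically nilpotent. By \eqref{colim} we obtain $s^*\colon\Et^\rev(\X)\to\Et(\X^\natural)$, and its values are overconvergent. We also write $s$ and $s^*$ after composing with $\X^\dagger\to\X^\natural$.

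\begin{definition}
Let $X=\Spec A$, let $\mathfrak a\subseteq A$ be an ideal, and let $Z=V(\mathfrak a)$ with its reduced structure. The \emph{tube} $\tube Z\subseteq X^\dagger$ consists of the maps $x\colon A\to R^\circ$ with $x(\mathfrak a)\subseteq R^{\circ\circ}$. The subsheaf $T(\mathfrak a)\subseteq\tube Z$ consists of those with $x(\mathfrak a)\subseteq\varpi R^\circ$ for some pseudo-uniformizer $\varpi$. We write $T_C\subseteq O_C^\dagger$ for the tube of the closed point.
\end{definition}

If $\mathfrak a$ is finitely generated, then $T(\mathfrak a)=\tube Z=s^{-1}(Z)$.

\begin{lemma}\label{coeff}
Let $Y\to\X^\natural$ be a map of v-stacks. If $\Et^\rev(\X)\to\Et(Y)$ is fully faithful, or an equivalence, then so is $\D^\rev(\X,\Lambda)\to\D_\et(Y,\Lambda)$.
\end{lemma}
\begin{proof}
On both sides, a bounded below complex is a spectrum object in truncated sheaves together with an action of $\Lambda$. The functor is left exact, so the claim holds for bounded below complexes. It remains to see that $\D^\rev$ is left-complete. Let $Z$ be a constructible closed subset of a comb $X$. Every connected component of $|Z|^\op$ has a unique closed point, so $\Gamma(|Z|^\op,-)$ is exact \cite[Lemma 7.2]{Sch17}. Hence $\D(|X|^\op,\Lambda)$ is left-complete, and this property passes to limits along t-exact functors.
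\end{proof}

\subsection{Facts about the two stacks}
We use the following results.
\begin{enumerate}
\item[(G1)] For a comb $X$, the groupoid $\B(X)$ is the quotient of $LG(X)$ by $\varphi$-conjugation \cite[Proposition 6.3, Lemma 6.4]{GIZ}.
\item[(G2)] $\B_{\le b}\to\B$ is a perfectly finitely presented closed immersion, an affine scheme over $\B$ meets finitely many strata, and $\B_b=[*/\underline{G_b(E)}]$. On a comb every $\underline{G_b(E)}$-torsor is trivial. See \cite[Theorem 6.8 and the proofs of Proposition 2.20 and Lemma 7.17]{GIZ}.
\item[(G3)] The map $\sigma\colon\B^\dagger\to\Bun_G$, $b\mapsto\mathcal E_b$, is v-surjective \cite[Corollary 6.15, Theorem 7.13]{GIZ}. Over $\Spa C$ every $G$-bundle comes from an element of $LG(k)$ \cite{Far20,Ans19}.
\item[(G4)] Over $\Spa(R,R^\circ)$, restriction of $\varphi$-equivariant vector bundles from $Y_{(0,\infty]}$ to $Y_{(0,\infty)}$ is fully faithful \cite[Proposition 2.1.3]{PR24}, \cite[Proposition 7.4]{GIZ}.
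\item[(G5)] $\M_b=\B^\dagger\times_{\B^\Diamond}\B_b^\Diamond$, compatibly with the maps to $\Bun_G$ and $[*/\underline{G_b(E)}]$ \cite[Theorems 6.13 and 7.13]{GIZ}.
\item[(G6)] $\tM_b\to*$ is partially proper and representable in locally spatial diamonds. It is an iterated torsor under Banach--Colmez spaces $\mathcal{BC}(\mathcal V[1])$ with $\mathcal V$ of negative slopes. The v-sheaf $\tM_b^\circ$ is a spatial diamond \cite[Propositions V.3.5 and V.3.6]{FS24}.
\end{enumerate}

\section{Sheaves on tubes}
The group $G$ plays no role in this section.

\subsection{Contraction by Frobenius}
We regard v-sheaves over $k$ as v-sheaves over $\F_q$. Put $\DD=\Spa\F_q(\!(t^{1/p^\infty})\!)$ and $Q=\DD/\varphi^{\mathbb Z}$. Products in this subsection, and all products with $\DD$ or $Q$, are over $\F_q$.

The $q$-th power map is an automorphism of the identity functor of perfectoid spaces over $\F_q$. It extends to an automorphism $Y\mapsto\varphi_Y$ of the identity functor of v-sheaves of spaces.

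\begin{lemma}\label{contraction}
Let $Y_0\subseteq Y$ be v-sheaves of sets, and let $\phi$ be one of the two automorphisms $\varphi_Y^{\pm1}\times\on{id}$ of $Y\times\DD$. Suppose that a subsheaf $N\subseteq Y\times\DD$ is a spatial diamond and that
\[
\phi(N)\subseteq N,\qquad\bigcup_{n\in\mathbb Z}\phi^n(N)=Y\times\DD,\qquad\bigcap_{n\in\mathbb Z}\phi^n(N)=Y_0\times\DD.
\]
Then $\Gamma(Y,F)\to\Gamma(Y_0,F)$ is an equivalence for every $F\in\Et(Y)$.
\end{lemma}
\begin{proof}
The functor $Y\mapsto(Y,\varphi_Y^{\pm1})$ is a section of the forgetful functor from v-sheaves with an automorphism to v-sheaves. Applied to $F\to Y$, it makes $F$ equivariant. Applied to sections, it exhibits $\Gamma(Y,F)$ as a retract of the homotopy fixed points $\Gamma(Y,F)^\phi$, naturally in $Y$. So it suffices to prove $\Gamma(Y,F)^\phi\simeq\Gamma(Y_0,F)^\phi$. This map is the limit, over affinoid perfectoid $S$, of the maps
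\begin{equation}\label{fixed}
\Gamma(Y\times S,F)^\phi\to\Gamma(Y_0\times S,F)^\phi,
\end{equation}
where $\phi$ acts trivially on $S$.

Fix $S$ and choose a map $S\to\DD$. Put $N_n=\phi^n(N)\times_\DD S$ and $P_n=\Gamma(N_n,F)$. Let $\alpha\colon P_n\to P_{n+1}$ be restriction, and let $\beta\colon P_{n+1}\to P_n$ be pullback along $\phi\colon N_n\to N_{n+1}$. The endomorphism $\phi$ acts on $P_n$ by $\beta\alpha$ and on $P_{n+1}$ by $\alpha\beta$. Both fixed point spaces classify pairs $(u,v)$ with identifications $\alpha u\simeq v$ and $\beta v\simeq u$. Hence restriction $P_n^\phi\to P_{n+1}^\phi$ is an equivalence.

The source of \eqref{fixed} is $\varprojlim_{n\to-\infty}P_n^\phi$. Its target is $\varinjlim_{n\to\infty}P_n^\phi$, by Lemma \ref{basic}(3) and because fixed points are a finite limit. So \eqref{fixed} is an equivalence.
\end{proof}

For $X=\Spec A$ and $S=\Spa(R,R^+)$, the sheaf $X^\dagger\times S$ is affinoid perfectoid. Its ring is $(A\otimes R^+)^\wedge_\varpi[\frac1\varpi]$, with the smallest ring of integral elements containing $R^+$.

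\begin{corollary}\label{hensel}
Let $X=\Spec A$ and $F\in\Et(X^\dagger)$.
\begin{enumerate}
\item For any ideal $\mathfrak a$ with $Z=V(\mathfrak a)$, we have $\Gamma(\tube Z,F)\simeq\Gamma(T(\mathfrak a),F)\simeq\Gamma(Z^\dagger,F)$.
\item Let $f\in A$, and let $U_f\subseteq X^\dagger$ be the locus where $f$ is invertible in $R$. Then $\Gamma(U_f,F)\simeq\Gamma(A[\frac1f]^\dagger,F)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $T(\mathfrak a)$ apply Lemma \ref{contraction} to $\varphi$ and $N=\{x(\mathfrak a)\subseteq tR^\circ\}$. For $U_f$ apply it to $\varphi^{-1}$ and $N=\{t\in x(f)R^\circ\}$. In each case $N$ is a closed subsheaf of $X^\dagger\times\DD$, so it is spatial. Its translates are given by $x(\mathfrak a)\subseteq t^{q^n}R^\circ$ and by $t\in x(f)^{q^n}R^\circ$, respectively, and the hypotheses follow.

Finally, $\tube Z$ is the filtered union of the $T(\mathfrak a')$ with $V(\mathfrak a')=Z$. Indeed, a point $x$ of $\tube Z$ lies in $T(\mathfrak a\cap x^{-1}(\varpi R^\circ))$.
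\end{proof}

\begin{lemma}\label{finitary}
For affine $X$, the functor $\Gamma(X^\dagger,-)$ commutes with filtered colimits of $n$-truncated sheaves. If $X=\varprojlim X_i$ is a cofiltered limit of affine schemes over $X_0$ and $F\in\Et(X_0^\dagger)$, then $\Gamma(X^\dagger,F)=\varinjlim\Gamma(X_i^\dagger,F)$.
\end{lemma}
\begin{proof}
For affinoid $S$, the product $S\times Q$ is an annulus with its ends glued, so it is a qcqs perfectoid space. Hence so is $X^\dagger\times\DD\times Q^m$. By descent, $\Gamma(X^\dagger,F)$ is the totalization of the spaces
\[\Gamma(X^\dagger\times Q^{m+1},F)=\Gamma(X^\dagger\times\DD\times Q^m,F)^{h\mathbb Z}.\]
All these limits are finite, and Lemma \ref{basic}(2),(3) applies.
\end{proof}

\subsection{Algebraically closed fields}
\begin{lemma}\label{retract}
Let $g\colon\DD\to\Spd\F_q$. On the v-site, $\mathbb Q\to Rg_*\mathbb Q$ is an isomorphism and $\F_p\to Rg_*\F_p$ has a retraction.
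\end{lemma}
\begin{proof}
For affinoid $S$, the punctured disc $S\times\DD$ is an increasing union of closed annuli. By Lemma \ref{basic}(3),(4), the first claim reduces to the acyclicity of a closed annulus over $\Spa C$. Higher Galois cohomology is torsion. So the rational \'etale cohomology of the annulus is that of its Berkovich space, which is contractible.

The restriction maps between the rings of these annuli have dense image, so $Rg_*\mathcal O=g_*\mathcal O$. The coefficient of $t^0$ is a retraction $g_*\mathcal O\to\mathcal O$ that commutes with $p$-th powers. The Artin--Schreier sequence gives the second claim.
\end{proof}

For an algebraically closed field $L\supseteq k$, put $\DD_L=\Spa L(\!(t^{1/p^\infty})\!)$. Every connected finite \'etale cover of $\DD_L$ is again of this form.

\begin{lemma}\label{field}
For every truncated space $M$ we have $M\simeq\Gamma(L^\dagger,\underline M)\simeq\Gamma(\Spd L,\underline M)$.
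\end{lemma}
\begin{proof}
The second equivalence follows from Lemma \ref{basic}(4) after taking products with affinoids. The sheaf $\Spd L$ is connected. By the Postnikov tower, it suffices to show that torsors under discrete groups are trivial and that constant abelian sheaves have no cohomology in degrees $i\ge2$.

For torsors we argue as in \cite{Ans23}. A torsor becomes trivial on a finite cover of $\DD_L$, which we rename $\DD_L$. The descent datum is a locally constant function on the punctured disc $\DD_L\times_L\DD_L$. It equals $1$ on the diagonal, and hence everywhere.

For abelian $M$, Lemma \ref{finitary} reduces us to $M=\F_\ell$, $\F_p$ or $\mathbb Q$. For $\ell\ne p$, pullback from $\Spd L$ to a geometric point is fully faithful on $\D_\et(-,\F_\ell)$ \cite[Theorem 19.5]{Sch17}. In the other two cases, Lemma \ref{retract} embeds $H^i(\Spd L,M)$ in $H^i(\DD_L,M)$, which is zero for $i\ge2$.
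\end{proof}

\begin{lemma}\label{point}
Every \'etale sheaf $F$ on $\Spd k$ is constant.
\end{lemma}
\begin{proof}
An \'etale sheaf of sets on $\Spd k$, or on $\Spa C$, becomes constant on some $\Spa C'$. The square of $\Spa C'$ over either base is connected \cite[Theorem 19.5]{Sch17}, so the sheaf is constant. We may therefore assume that $\pi_0F=*$.

It is enough to find a global section. Indeed, $\Omega F$ is then constant by induction on the level of truncation. By Lemma \ref{field} it is constant as a group, so $F=B\Omega F$ is constant. Moreover, a section of $\tau_{\le1}F$ lifts to $F$, since the obstructions lie in higher cohomology groups of constant abelian sheaves. So let $F$ be a gerbe.

Let $C$ be a completed algebraic closure of $k(\!(t)\!)$. The gerbe has an object over some $\Spa C'$ with $C'\supseteq C$. This space is a cofiltered limit of nonempty rational subsets of finite-dimensional balls over $C$, and each of these has a $C$-point. Using Lemma \ref{basic}(3) twice and replacing $\DD_k$ by a finite cover, we find $x\in F(\DD_k)$. The sheaf $\underline{\on{Aut}}(x)$ is constant over $\Spa C$. So it is a discrete group $H$ with a continuous action of the absolute Galois group of $k(\!(t)\!)$.

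This action has open kernel. To see this, let $\eta$ be the Gauss point of a circle $|t|=r$ in the punctured disc $\DD_k\times_k\Spa C$. A connected finite cover of $\DD_k$ has a single point over $\eta$, namely the Gauss point of the corresponding circle. Hence the Galois group at $\eta$ surjects onto that of $k(\!(t)\!)$. The two pullbacks of $x$ to $\eta$ differ by an $\underline H$-torsor, so they become isomorphic over a finite extension of the residue field. The second pullback has constant automorphism sheaf, and the claim follows.

After a further finite cover we have $\underline{\on{Aut}}(x)=\underline H$. The groupoid $P=\DD_k\times_F\DD_k$ is an $\underline H$-bitorsor over the punctured disc $\DD_k\times_k\DD_k$. It is locally connected, and each component surjects onto the disc. For $h\in H$, the function $y\mapsto yhy^{-1}$ from $P$ to $H$ is locally constant. Hence
\[P'=\{y\in P: yhy^{-1}=h\text{ for all }h\in H\}\]
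is a union of components. It is a subgroupoid containing the identities. Thus $[\DD_k/P']$ is a gerbe over $\Spd k$, banded by the center of $H$, and it maps to $F$. It has a section by Lemma \ref{field}.
\end{proof}

\subsection{Valuation rings and combs}
Here all valuation rings have algebraically closed fraction field. A constructible interval in the spectrum of such a ring is again such a spectrum.

\begin{definition}
Let $X$ be affine. A sheaf $F\in\Et(X^\dagger)$ is \emph{tubular} if the following conditions hold.
\begin{enumerate}
\item[(a)] For every valuation ring $V$ and every map $\Spec V\to X$, there is a finite partition of $\Spec V$ into constructible intervals $I$ such that $F$ is constant on each $I^\dagger$.
\item[(b)] For every map $\Spec O_C\to X$, the sheaf $F$ is constant on $T_C$.
\end{enumerate}
\end{definition}

By Corollary \ref{hensel} and Lemma \ref{field}, we have $\Gamma(T_C,\underline M)=M$.

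\begin{lemma}\label{valuation}
Let $V$ be a valuation ring, $F$ a tubular sheaf on $V^\dagger$, and $L\supseteq V$ an algebraically closed field. Then $\Gamma(V^\dagger,F)\simeq\Gamma(L^\dagger,F)$.
\end{lemma}
\begin{proof}
By (a) and Lemma \ref{field} we may take $L=\on{Frac}V$. Let $f\in V$ be a nonzero nonunit and $\mathfrak q=\sqrt{fV}$. We first show that the assertion for $V[\frac1f]$ and $V/\mathfrak q$ implies it for $V$.

The open subsheaves $T=T(fV)$ and $U_f$ cover $V^\dagger$. Let $O_C$ be the $f$-adic completion of $V_{\mathfrak q}$. It has rank one and residue field $\kappa(\mathfrak q)$. By Corollary \ref{hensel}(1) and the hypothesis,
\[
\Gamma(T,F)\simeq\Gamma((V/\mathfrak q)^\dagger,F)\simeq\Gamma(\kappa(\mathfrak q)^\dagger,F)\simeq\Gamma(T_C,F).
\]
A point of $T\cap U_f$ is a map $V\to R^\circ$ that sends $f$ to a pseudo-uniformizer. If $a\notin\mathfrak q$, then every power of $a$ divides $f$, so $a$ becomes a unit of $R^\circ$. Thus these points are the continuous $k$-algebra maps $C\to R$. In other words $T\cap U_f=\Spa(C,k+C^{\circ\circ})\subseteq T_C$. By (b) and Lemma \ref{basic}(4), we get $\Gamma(T,F)\simeq\Gamma(T\cap U_f,F)$. The Mayer--Vietoris square and Corollary \ref{hensel}(2) now give
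\[
\Gamma(V^\dagger,F)\simeq\Gamma(U_f,F)\simeq\Gamma(V[\tfrac1f]^\dagger,F)\simeq\Gamma(L^\dagger,F).
\]

By induction on the rank, the lemma holds when $V$ has finite rank. Any $V$ is the filtered union of its intersections with the algebraically closed subfields of $L$ of finite transcendence degree over $k$, and these have finite rank. So Lemma \ref{finitary} gives the assertion for all $V$ when $F$ is constant. In general we induct on the number of intervals in (a). The interval containing the generic point is $\Spec V[\frac1f]$ for some $f$, and the first step applies.
\end{proof}

\begin{theorem}\label{tubes}
For every stack $\X$, the functor $s^*\colon\Et^\rev(\X)\to\Et(\X^\dagger)$ is fully faithful. Its essential image contains every sheaf whose pullback to $X^\dagger$ is tubular for all combs $X\to\X$.
\end{theorem}
\begin{proof}
By \eqref{colim} we may assume that $\X=X$ is a comb. For $Z\subseteq X$ constructible and closed, Corollary \ref{hensel} gives
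\begin{equation}\label{push}
(s_*F)(Z)=\Gamma(\tube Z,F)=\Gamma(Z^\dagger,F).
\end{equation}
Let $x\in X$ have closure $\Spec V$. By Lemma \ref{finitary}, the stalk $(s_*F)_x$ is $\Gamma(V^\dagger,F)$.

Suppose that $F$ is tubular. We show that $s^*s_*F\to F$ is an equivalence. A geometric point $y\colon\Spa(C,C^+)\to X^\dagger$ corresponds to a map $\Spec O_C\to X$. Let $x$ be the image of the closed point and $L$ the residue field of $O_C$. On sections over $y$ the counit is the composite
\[
(s_*F)_x\to\Gamma(T_C,F)\to F(y).
\]
The second arrow is an equivalence by (b). The first is identified with $\Gamma(V^\dagger,F)\to\Gamma(L^\dagger,F)$ by Corollary \ref{hensel}. It is an equivalence by Lemma \ref{valuation}.

Now write $|X|^\op$ as a cofiltered limit of finite spectral spaces $P_i$, with projections $p_i$. If $F_0$ is pulled back from some $P_i$, then $s^*F_0$ is tubular. So the unit $F_0\to s_*s^*F_0$ becomes an equivalence after applying $s^*$. Since $s$ is surjective, the unit is itself an equivalence. An arbitrary $F_0$ is the filtered colimit of the $p_i^*p_{i*}F_0$. By \eqref{push} and Lemma \ref{finitary}, $s_*s^*$ commutes with this colimit.
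\end{proof}

\section{The specialization map}
\subsection{A loop group presentation of $\Bun_G$}
For $S=\Spa(R,R^+)$ put $\A=\W(R^\circ)$ and
\[
I=\bigcup_\varpi[\varpi]\A,\qquad I'=\ker(\A\to\W(\overline R)),\qquad\overline B(R)=(\A/I)[\tfrac1\pi],
\]
where $\varpi$ runs over pseudo-uniformizers. The ring $\A$ is $(\pi,[\varpi])$-adically complete and $I\subseteq I'\subseteq\sqrt{(\pi,[\varpi])}$. So $\A$ is henselian along both ideals. The rings $\A/I$ and $\W(\overline R)$ are $\pi$-torsion free and have the same reduction modulo $\pi$. Hence $\pi$ acts bijectively on $J=I'/I$, and
\begin{equation}\label{milnor}
\A/I=\overline B(R)\times_{\W(\overline R)[1/\pi]}\W(\overline R).
\end{equation}
Let $\LL=LG^\dagger$, so that $\LL(S)=G(\A[\frac1\pi])$. Let $\K\subseteq\K'\subseteq\LL$ be the kernels of the maps to $G(\overline B(R))$ and to $LG(\overline R)$. Fix a parahoric model $\mathcal G$ of $G$.

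\begin{lemma}\label{lift}
If $S$ is a product of points, then $\LL(S)$ surjects onto $LG(\overline R)$ and onto $G(\overline B(R))$.
\end{lemma}
\begin{proof}
The affine Grassmannian $\on{Gr}=LG/L^+\mathcal G$ is a union of perfectly finitely presented schemes \cite{Zhu17,BS17}. On combs it is the naive quotient, since \'etale covers split.

We claim that $\on{Gr}(R^\circ)\to\on{Gr}(\overline R)$ is surjective. By finite presentation this can be checked on each connected component. There the ring map is a quotient $V\to V/\mathfrak p$ of a valuation ring with algebraically closed fraction field. This map has a section as a map of $k$-algebras. Indeed, a maximal subfield of $V_{\mathfrak p}$ containing $k$ maps isomorphically to $\kappa(\mathfrak p)$, and $V$ is the preimage of $V/\mathfrak p$ in $V_{\mathfrak p}$. This proves the claim.

After multiplying by an element of $\LL(S)$, we may thus assume that the element to be lifted has image in $\mathcal G(\W(\overline R))$. In the second case it then lies in $\mathcal G(\A/I)$, by \eqref{milnor}. In both cases it lifts to $\mathcal G(\A)$, because $\mathcal G$ is smooth and $\A$ is henselian along $I$ and $I'$.
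\end{proof}

For a sheaf of groups $H$ with Frobenius, write $[H/_\varphi H]$ for the quotient by $\varphi$-conjugation.

\begin{proposition}\label{present}
The map $\sigma$ and the reduction map $\B^\dagger\to\B^\natural$ induce identifications
\[
\B^\dagger=[\LL/_\varphi\LL],\qquad\Bun_G=[(\LL/\K)/_\varphi(\LL/\K)],\qquad\B^\natural=[(\LL/\K')/_\varphi(\LL/\K')].
\]
\end{proposition}
\begin{proof}
The first and third follow from (G1) and Lemma \ref{lift}. For the second, $\LL\to\Bun_G$ is surjective by (G3), and $\LL/\K$ is the sheafification of $S\mapsto G(\overline B(R))$. So it suffices to show that
\begin{equation}\label{isom}
\on{Isom}(\mathcal E_b,\mathcal E_{b'})=\{g\in G(\overline B(R)): gb=b'\varphi(g)\}
\end{equation}
for $b,b'\in\LL(S)$, compatibly with composition. We compare both sides with $\varphi$-modules over $B=\mathcal O(Y_{[1,\infty]})$, formed over $\Spa(R,R^\circ)$. We have $B=\A_1[\frac1\pi]$, where $\A_1=\A\langle x\rangle/(\pi x-[\varpi])$ is the $\pi$-adic completion of $\A[[\varpi]/\pi]$. For $\epsilon=q^{-n}$ this gives $B/[\varpi^\epsilon]=\A[\frac1\pi]/[\varpi^\epsilon]$. Hence $\overline B(R)=\varinjlim_\epsilon B/[\varpi^\epsilon]$.

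By the Tannakian formalism and internal Homs, it remains to compare the invariants of an operator $u=b\varphi$ with $b\in\mathrm{GL}_r(\A[\frac1\pi])$. By (G4), the global sections of $\mathcal E_b$ are the invariants of $u$ in $B^r$. Choose $c$ such that $\pi^cb$ is integral. Since $[\varpi]\in\pi\A_1$, we have
\[
u^m([\varpi^\epsilon]\A_1^r)\subseteq\pi^{\lfloor\epsilon(q^m-1)\rfloor-cm}[\varpi^\epsilon]\A_1^r.
\]
The exponent tends to infinity. So $\sum_mu^m$ converges on $[\varpi^\epsilon]B^r$ and inverts $1-u$ there. Therefore $u$ has the same invariants in $B^r$, in $(B/[\varpi^\epsilon])^r$, and in the colimit $\overline B(R)^r$.
\end{proof}

\begin{definition}
The \emph{specialization map} $\spe\colon\Bun_G\to\B^\natural$ is the map induced by $\LL/\K\to\LL/\K'$.
\end{definition}

It is surjective and natural in $G$, and $\spe\circ\sigma$ is the reduction map. It sends $\mathcal E_b$ to $b$ for $b\in LG(k)$.

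\subsection{The fibers}
\begin{proposition}\label{ball}
Theorem \ref{introB} holds.
\end{proposition}
\begin{proof}
Let $\mathcal J=\K'/\K$. By \eqref{milnor} and Lemma \ref{lift}, it is the sheafification of $S\mapsto\ker(\mathcal G(\A/I)\to\mathcal G(\A/I'))$. Choose \'etale coordinates on $\mathcal G$ centered at the unit section. Since $\A/I$ is henselian along $J$, they identify this kernel with the pointed set $J^{\dim G}$. The map $(a,v)\mapsto[a]v$ is a homotopy $\mathbb B\times\mathcal J\to\mathcal J$ from the constant map to the identity. Hence $F(S)\simeq F(S\times\mathcal J^m)$ for all $m$.

By descent we may assume that $Y=S$ and that $S\to\B^\natural$ lifts to $\LL/\K$. The fiber of $\spe$ is then a quotient of $S\times\mathcal J$ by an action of $\mathcal J$. Its bar construction has terms $S\times\mathcal J^{m+1}$, and the claim follows.
\end{proof}

\section{Two comparison theorems}
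\subsection{The comparison of topoi}
Let $(\Y,\mathcal N)$ be $(\Bun_G,\K)$ or $(\B^\natural,\K')$. Write $\sigma\colon\B^\dagger\to\Y$ for the quotient map and $\Psi\colon\Et^\rev(\B)\to\Et(\Y)$ for the pullback functor. Then $\sigma^*\Psi=s^*$.

\begin{theorem}\label{main}
In both cases $\Psi$ is an equivalence.
\end{theorem}

Together with Lemma \ref{coeff} this gives Theorem \ref{introA}. The other properties stated there hold for any pullback functor.

\begin{lemma}\label{descend}
For $F_0\in\Et^\rev(\B)$ and $F\in\Et(\Y)$, pullback gives an equivalence
\[\Map(\Psi F_0,F)\simeq\Map(s^*F_0,\sigma^*F).\]
\end{lemma}
\begin{proof}
For a v-stack $W\to\Y$, let $h(W)$ be the space of maps from $(\Psi F_0)|_W$ to $F|_W$. This is a truncated v-sheaf. We must show that $h(\Y)\simeq h(\B^\dagger)$.

\emph{Step 1.} Let $X\to\B$ be a comb, and let $X^\dagger\times\mathcal N^m$ map to $\Y$ through the first projection. We claim that $h(X^\dagger)\simeq h(X^\dagger\times\mathcal N^m)$. A sheaf on $|X|^\op$ is a colimit of quasi-compact opens. So it suffices to show that
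\begin{equation}\label{kernel}
\Gamma(\tube Z,F)\simeq\Gamma(\tube Z\times\mathcal N^m,F)
\end{equation}
for $Z\subseteq X$ constructible and closed.

Embed $G$ in some $\mathrm{SL}_n$. Let $Y_c\subseteq LG$ be the closed affine subscheme on which $\pi^cg$ is integral. Expand the entries of $g-1$ as $\sum_{i\ge-c}[a_i]\pi^i$, and let $\mathfrak a_c\subseteq\mathcal O(Y_c)$ be generated by all the coefficients $a_i$. Then $V(\mathfrak a_c)=\{1\}$. The sheaf $\K$ is the union of the $T(\mathfrak a_c)$, and $\K'$ is the union of the tubes of $\{1\}$ in the $Y_c^\dagger$. Hence $\tube Z\times\mathcal N^m$ is an increasing union of subsheaves of the $(X\times Y_c^m)^\dagger$ to which Corollary \ref{hensel}(1) applies. All of them have center $Z\times\{1\}$. So both sides of \eqref{kernel} restrict isomorphically to $\Gamma(Z^\dagger,F)$.

\emph{Step 2.} By Proposition \ref{present}, $\sigma$ is the realization of a map of bar constructions with terms $\LL^r\to(\LL/\mathcal N)^r$. It suffices to show that $h$ inverts each of these maps. Such a map is an $\mathcal N^r$-torsor, so its \v Cech nerve has terms $\LL^r\times\mathcal N^{rm}$. These map to $\Y$ through the first projection. Apply \eqref{colim} to $\LL^r=(LG^r)^\dagger$. Step 1 gives $h(\LL^r)\simeq h(\LL^r\times\mathcal N^{rm})$ for all $m$. So $h$ is constant on the \v Cech nerve, and $h((\LL/\mathcal N)^r)\simeq h(\LL^r)$.
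\end{proof}

\begin{lemma}\label{istubular}
For $F\in\Et(\Y)$ and any comb $X\to\B$, the pullback of $F$ to $X^\dagger$ is tubular.
\end{lemma}
\begin{proof}
We may assume $\Y=\Bun_G$. By Lemma \ref{point}, it suffices to show that the relevant maps to $\Bun_G$ factor through $\Spd k$.

For (a), take the Newton stratification of $\Spec V$. By (G2) it is a finite partition into constructible intervals $I$, and each map $I\to\B$ factors through $\Spec k$.

For (b), a map $\Spec O_C\to\B$ is given by some $b\in LG(O_C)$. By (G3) and \eqref{isom}, $b$ is $\varphi$-conjugate in $G(\overline B(C))$ to an element $b_0\in LG(k)$. A point $O_C\to R^\circ$ of $T_C$ sends $C^{\circ\circ}$ into $R^{\circ\circ}$, so it induces a map $\overline B(C)\to\overline B(R)$. By \eqref{isom} again, $\mathcal E_b\cong\mathcal E_{b_0}$ over all of $T_C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{descend} and Theorem \ref{tubes} show that $\Psi$ is fully faithful. Let $F\in\Et(\Y)$. By Lemma \ref{istubular} and Theorem \ref{tubes}, there is an equivalence $s^*F_0\simeq\sigma^*F$ for some $F_0$. By Lemma \ref{descend} it comes from a map $\Psi F_0\to F$. This map is an equivalence because $\sigma$ is surjective.
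\end{proof}

\subsection{The comparison with Zhu's category}
Let $\ell\ne p$ and $\Lambda=\F_\ell$. After Verdier duality, Zhu's category of an affine scheme is $\Shv^!(X)=\on{Ind}(\D^b_c(X,\Lambda)^\op)$, with $f^!$ and $\otimes^!$ induced by $f^*$ and $\otimes$. The category $\Shv^!(\B)$ is the limit over affine schemes mapping to the \'etale quotient $[LG/_\varphi LG]$. On combs this quotient agrees with $\B$.

By \cite[Theorem 1.2]{Zhu25}, taking the fiber at $b$ identifies $\Shv^!(\B_b)$ with the derived category of smooth representations of $G_b(E)$. Moreover $\Shv^!(\B)$ is compactly generated, and an object is compact exactly when its $!$-restrictions to the strata are compact and almost all zero. The same statements hold for $\D_\et(\Bun_G,\Lambda)$ with $*$-restrictions \cite[Proposition V.2.2, Theorem V.4.1]{FS24}.

\begin{proposition}\label{zhu}
Restriction to combs is a symmetric monoidal equivalence $\Shv^!(\B)\simeq\D^\rev(\B,\Lambda)$.
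\end{proposition}
\begin{proof}
Let $X$ be a comb, and write $|X|$ as a limit of finite posets $P_i$. The local rings of $X$ are strictly henselian, so $\D^b_c(X,\Lambda)=\varinjlim\on{Fun}(P_i,\on{Perf}(\Lambda))$. Taking duals pointwise identifies the opposite category with $\varinjlim\on{Fun}(P_i^\op,\on{Perf}(\Lambda))$. By the exactness noted in the proof of Lemma \ref{coeff}, the ind-completion of the latter is $\D(|X|^\op,\Lambda)$. We obtain a symmetric monoidal functor $r\colon\Shv^!(\B)\to\D^\rev(\B,\Lambda)$ that preserves colimits.

The opposite of the standard t-structure gives t-structures on the $\Shv^!(X)$, and all pullbacks are t-exact. Let $F,F'\in\Shv^!(X)$ with $F'$ bounded below. We claim that $Y\mapsto\RHom_Y(F,F')$ is a v-hypersheaf on affine $X$-schemes. We may take $F$ constructible. The presheaf is then a filtered colimit of uniformly bounded below Hom-complexes between constructible complexes. These satisfy v-descent \cite[\S5]{BM21}, which proves the claim. Combs form a basis, so $r$ is fully faithful on bounded below objects.

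A compact object $F$ of $\Shv^!(\B)$ is bounded below. Indeed, for large $n$ the truncation $\tau^{<-n}F$ vanishes on every stratum, so it is zero. Next, $\Psi r$ is t-exact and preserves the fiber at each $b$ with its $G_b(E)$-action. So it sends $i_{b*}\cInd_K^{G_b(E)}\Lambda$ to $j_{b!}\cInd_K^{G_b(E)}\Lambda$, where $i_b\colon\B_b\to\B$. For pro-$p$ subgroups $K$ these are compact generators of the two categories. Hence $\Psi r$ is an equivalence, and so is $r$.
\end{proof}

\section{Sheaves on $\Bun_G$ at $\ell=p$}\label{modp}
\subsection{Strata and gluing}
Let $\Lambda$ be any commutative ring.

\begin{proof}[Proof of Theorem \ref{introC}(1)]
By (G2), $\B_b^\dagger=\B_b^\natural=[*/\underline{G_b(E)}]$. This is a locally closed substack of $\B^\natural$, and its preimage under $\spe$ is $\Bun_G^b$. Extension by zero identifies complexes on a locally closed substack with complexes that vanish outside it. So Theorem \ref{introA} gives $\D_\et(\Bun_G^b,\Lambda)\simeq\D_\et([*/\underline{G_b(E)}],\Lambda)$.

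For a profinite set $P$ we have $\underline P=X^\dagger$, where $X=\Spec C^0(P,k)$ is a comb. Every \'etale sheaf on it is tubular by Lemma \ref{point}. So Theorem \ref{tubes} gives $\D_\et(\underline P,\Lambda)=\D(P,\Lambda)$. By descent, $\D_\et([*/\underline{G_b(E)}],\Lambda)$ is the totalization of the categories $\D(G_b(E)^n,\Lambda)$. This is the left completion of the derived category of smooth representations \cite[\S5.1]{HM24}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introC}(2)]
For a comb $X\to\B$, the closed subscheme $X_{\le b}$ is a comb, and it is open in $|X|^\op$. So $\B_{\le b}$ defines an open subtopos of the reversed topos. Under $\Psi$ it corresponds to $\Bun_G^{\le b}$. Theorem \ref{tubes}, applied to $\B_{\le b}$, then shows that
\[
\D_\et(\Bun_G^{\le b},\Lambda)\to\D_\et(\B_{\le b}^\dagger,\Lambda)
\]
is fully faithful. Since $\Spec R$ is dense in $\Spec R^\circ$, (G5) exhibits $\M_b$ as an open substack of $\B_{\le b}^\dagger$. The preimage of $\Bun_G^b$ in $\B_{\le b}^\dagger$ is the closed substack $\B_b^\dagger$, which is the origin $e\colon[*/\underline{G_b(E)}]\to\M_b$. By excision, for every smooth representation $\rho$ we get
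\[
\RHom(j_{b!}\rho,F)=\RHom_{\M_b}(e_*\rho,F).
\]
For $\rho=\cInd_K^{G_b(E)}\Lambda$, this is the fiber of $R\Gamma([\tM_b/\underline K],F)\to R\Gamma([\tM_b^\circ/\underline K],F)$.

It remains to show that $R\Gamma([\tM_b/\underline K],F)=R\Gamma([*/\underline K],F)$. By left completeness we may take $F$ bounded below. By \eqref{colim} we may pull back to $X^\dagger$ for a comb $X\to\B_{\le b}$. Finitely generated ideals on a comb are principal, so the open stratum $X_b$ is the nonvanishing locus of a function $f$. The preimages of $\M_b$ and of its origin are $U_f$ and $X_b^\dagger$. The $\underline{G_b(E)}$-torsor is trivial on the comb $X_b$. So at level $K$ we get disjoint unions of copies of $U_f$ and $X_b^\dagger$, and Corollary \ref{hensel}(2) applies.
\end{proof}

\subsection{Compact generation}
Assume now that $E$ has characteristic $0$. A torsion-free compact $p$-adic Lie group has $p$-cohomological dimension equal to its dimension, by results of Lazard and Serre \cite{Ser65}.

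\begin{lemma}\label{cd}
Let $Y=\tM_b^\circ$. There is an integer $d$ such that $H^i(Y,F)=0$ for all $i>d$ and all overconvergent sheaves $F$ of $\F_p$-vector spaces.
\end{lemma}
\begin{proof}
For a quasi-separated locally spatial diamond $Z$, let $c(Z)$ be the supremum of the cohomological dimensions of its quasi-compact opens, for such sheaves.

\emph{Step 1.} For a map $Z'\to Z$ we have $c(Z')\le c(Z)+\sup_zc(Z'_z)$, where $z$ runs over rank one geometric points. Indeed, consider a map between quasi-compact opens. By Lemma \ref{basic}(3),(4), the \'etale higher direct images of an overconvergent sheaf are overconvergent, and their stalks are the cohomology groups of the fibers. The Leray spectral sequence gives the inequality.

\emph{Step 2.} We show that $c(\tM_b\times_k\Spa C)$ is finite. Torsors under $\mathcal{BC}(\mathcal V[1])$ are trivial over geometric points, since $H^2$ of $\mathcal V$ vanishes. By (G6) and Step 1, it suffices to bound $c(\mathcal{BC}(\mathcal V[1])_C)$ independently of $C$. Let $h$ be the rank of $\mathcal V$. As the slopes are negative, there is an exact sequence $0\to\mathcal V\to\mathcal O^h\to\mathcal T\to0$ with $\mathcal T$ torsion of length $m=-\deg\mathcal V$. Thus
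\[\mathcal{BC}(\mathcal V[1])=\mathcal{BC}(\mathcal T)/\underline{E^h}.\]
The space $\mathcal{BC}(\mathcal T)$ is an iterated extension of $m$ affine lines over untilts. A quasi-compact rigid curve over an algebraically closed field has torsion cohomological dimension at most $2$ \cite[\S2.8]{Hub96}. So $c(\mathcal{BC}(\mathcal T))\le2m$ by Step 1.

Let $W\subseteq\mathcal{BC}(\mathcal V[1])$ be a quasi-compact open, with preimage $\widetilde W$ in $\mathcal{BC}(\mathcal T)$. Then $W$ is the sequential colimit of the v-sheaves $W_n=\widetilde W/\underline{\pi^{-n}O_E^h}$. Each $W_n$ is a torsor over $W$ under a countable group, so it is a countable increasing union of quasi-compact opens. By Hochschild--Serre, these opens have cohomological dimension at most $2m+h[E:\mathbb Q_p]$. The two sequential limits add at most $2$.

\emph{Step 3.} Let $C$ be a completed algebraic closure of $k(\!(t)\!)$. The diamond $Y\times\DD=Y\times_k\DD_k$ is a countable increasing union of quasi-compact opens. The Galois group of $k(\!(t)\!)$ has $p$-cohomological dimension $1$. Finally, $Y\times Q$ is the quotient of $Y\times\DD$ by $\mathbb Z$. Hence $H^i(Y\times Q,F)=0$ for $i>c(\tM_b\times_k\Spa C)+3$.

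\emph{Step 4.} Let $g\colon Y\times Q\to Y$, which is qcqs. We claim that $F\otimes Rg_*\F_p\to Rg_*g^*F$ is an isomorphism on the v-site. Locally $F$ comes from a module over $C^0(\pi_0S,\F_p)$. Every such module is flat, hence a filtered colimit of finite free modules. Both sides commute with filtered colimits, and the claim follows. By Lemma \ref{retract}, $\F_p\to Rg_*\F_p$ has a retraction, obtained by pulling back further to $Y\times\DD$. So $R\Gamma(Y,F)$ is a direct summand of $R\Gamma(Y\times Q,F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introC}(3)]
Let $K$ be torsion-free and pro-$p$. By Theorem \ref{main}, every \'etale sheaf on $\Bun_G$ is overconvergent. Filter a sheaf of $\Lambda$-modules by powers of $p$ and apply Lemma \ref{cd} and Hochschild--Serre. We find that the last two functors in the triangle of part (2) have finite cohomological dimension. They commute with uniformly bounded below direct sums, since $K$ is profinite and $\tM_b^\circ$ is spatial. By left completeness they commute with all direct sums. Hence $j_{b!}\cInd_K^{G_b(E)}\Lambda$ is compact.

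Suppose that $F$ is right orthogonal to all these objects. We show that $j_b^*F=0$ by induction on $b$, which is possible since $B(G)_{\le b}$ is finite. If $F$ vanishes on $\Bun_G^{<b}$, then it vanishes on $\tM_b^\circ$. The triangle gives $R\Gamma(K,j_b^*F)=0$ for all small $K$. These groups $K$ have the same finite cohomological dimension, so the colimit over $K$ is the underlying complex of $j_b^*F$. Hence $j_b^*F=0$.
\end{proof}

\begin{thebibliography}{GHILZ26}
\bibitem[Ans19]{Ans19} J.~Ansch\"utz, Reductive group schemes over the Fargues--Fontaine curve, \emph{Math. Ann.} 374 (2019), 1219--1260.
\bibitem[Ans23]{Ans23} J.~Ansch\"utz, $G$-bundles on the absolute Fargues--Fontaine curve, \emph{Acta Arith.} 207 (2023), 351--363.
\bibitem[BM21]{BM21} B.~Bhatt and A.~Mathew, The arc-topology, \emph{Duke Math. J.} 170 (2021), 1899--1988.
\bibitem[BS17]{BS17} B.~Bhatt and P.~Scholze, Projectivity of the Witt vector affine Grassmannian, \emph{Invent. Math.} 209 (2017), 329--423.
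\bibitem[Far20]{Far20} L.~Fargues, $G$-torseurs en th\'eorie de Hodge $p$-adique, \emph{Compos. Math.} 156 (2020), 2076--2110.
\bibitem[FF18]{FF18} L.~Fargues and J.-M.~Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, \emph{Ast\'erisque} 406 (2018).
\bibitem[FS24]{FS24} L.~Fargues and P.~Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.
\bibitem[Fuj97]{Fuj97} K.~Fujiwara, Rigid geometry, Lefschetz--Verdier trace formula and Deligne's conjecture, \emph{Invent. Math.} 127 (1997), 489--533.
\bibitem[GHILZ26]{GHILZ} I.~Gleason, L.~Hamann, A.~B.~Ivanov, J.~Louren\c co and K.~Zou, On the schematic and analytic constructions of the local Langlands category, arXiv:2606.02799.
\bibitem[GIZ]{GIZ} I.~Gleason, A.~B.~Ivanov and F.~Zillinger, Meromorphic vector bundles on the Fargues--Fontaine curve, arXiv:2307.00887.
\bibitem[Gle24]{Gle24} I.~Gleason, Specialization maps for Scholze's category of diamonds, \emph{Math. Ann.} (2024).
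\bibitem[Gle26]{Gle26} I.~Gleason, Stacks of $p$-adic shtukas and spatial kimberlites, arXiv:2601.02741.
\bibitem[Heu21]{Heu21} B.~Heuer, Line bundles on perfectoid covers: case of good reduction, preprint, 2021.
\bibitem[HM24]{HM24} C.~Heyer and L.~Mann, 6-functor formalisms and smooth representations, arXiv:2410.13038.
\bibitem[Hub96]{Hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.
\bibitem[PR24]{PR24} G.~Pappas and M.~Rapoport, $p$-adic shtukas and the theory of global and local Shimura varieties, \emph{Camb. J. Math.} 12 (2024), 1--164.
\bibitem[Sch17]{Sch17} P.~Scholze, \'Etale cohomology of diamonds, arXiv:1709.07343.
\bibitem[Ser65]{Ser65} J.-P.~Serre, Sur la dimension cohomologique des groupes profinis, \emph{Topology} 3 (1965), 413--420.
\bibitem[Var07]{Var07} Y.~Varshavsky, Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara, \emph{Geom. Funct. Anal.} 17 (2007), 271--319.
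\bibitem[Zhu17]{Zhu17} X.~Zhu, Affine Grassmannians and the geometric Satake in mixed characteristic, \emph{Ann. of Math.} 185 (2017), 403--492.
\bibitem[Zhu25]{Zhu25} X.~Zhu, Tame categorical local Langlands correspondence, arXiv:2504.07482.
\end{thebibliography}
\end{document}
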